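\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\Dist}{\textsc{Dist}}
\newcommand{\Anc}{\textsc{Anc}}
\newcommand{\Tri}{\textsc{Tri}}
\newcommand{\Find}{\textsc{Find}}
\newcommand{\Owner}{\textsc{Owner}}
\newcommand{\Face}{\textsc{Face}}

\title{Exact Distance Oracles for Planar Graphs with\\ $O(n)$ Space and $O(n^\epsilon)$ Query Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed $\epsilon>0$, we give an exact distance oracle for $n$-vertex planar directed graphs that occupies $O(n)$ words and answers queries in $O(n^\epsilon)$ time. The best earlier query time in linear space was $O(n^{1/2+\epsilon})$, due to Mozes and Sommer and to Nussbaum.
\end{abstract}

\section{Introduction}
A distance oracle is a data structure that reports the distance between any two vertices of a graph. Storing the distance matrix gives constant query time and quadratic space. Storing only the graph requires a search for every query. It is natural to ask how fast queries can be when the oracle is at most a constant factor larger than the graph.

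We study this question for exact distances in weighted planar directed graphs. Fakcharoenphol and Rao~\cite{FR} obtained $\tilde O(\sqrt n)$ query time with $O(n\log n)$ space. Mozes and Sommer~\cite{MS} and Nussbaum~\cite{Nus} reduced the space to $O(n)$, with query time $O(n^{1/2+\epsilon})$. Mozes and Sommer asked whether the tradeoff of space $S$ against query time about $n/\sqrt S$ can be improved. For superlinear space, this was answered using Voronoi diagrams~\cite{Cab,CDW,GMWW,LP}. In particular, Charalampopoulos et al.~\cite{JACM} obtained $n^{o(1)}$ query time with $n\log^{2+o(1)}n$ space, and Mozes and Prigan~\cite{MP} recently showed how to build their oracles in almost linear time. For linear space, we know of no improvement on the exponent $1/2$.

In this paper, we show that the exponent can be made arbitrarily small: $O(n)$ space suffices for $O(n^\epsilon)$ query time. The preprocessing time is polynomial, and we do not try to optimize it.

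Section~\ref{sec:defs} contains definitions and basic facts about Voronoi diagrams. Section~\ref{sec:old} outlines the oracle of~\cite{JACM} and explains where its space goes. Our oracle is presented in Section~\ref{sec:new}, and Section~\ref{sec:end} lists some open problems. Two proofs that use only standard techniques are in the appendix.

\section{Definitions and Basic Results}\label{sec:defs}
Let $G$ be an $n$-vertex plane directed graph with real edge lengths and no negative cycles. A word holds an integer of $O(\log n)$ bits or a signed sum of edge lengths. Lengths are only added, subtracted, and compared.

We make the lengths non-negative with a feasible price function~\cite{MW}. By a standard transformation (see~\cite{MP}), we may assume that $G$ is a triangulation of bounded degree and that every edge can be traversed in both directions. Missing directions get lengths too large to matter. We replace each length $l$ by a triple $(l,1,\rho)$, ordered lexicographically, where $\rho$ is a random integer of $O(\log n)$ bits. Lengths are then positive, and the length of a path records its number of edges. By the isolation lemma~\cite{MVV}, we may assume that shortest paths are unique in each of the polynomially many subgraphs considered below. This is checked during preprocessing.

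\paragraph{Pieces and holes.}
We identify a set of faces with the subgraph formed by their edges. A \emph{piece} is a set of faces that is connected in the dual graph. Its \emph{holes} are the connected components, in the dual, of the remaining faces. A hole $R$ is thus a subgraph of $G$. Since $R$ and its complement are both connected in the dual, $R$ is bounded by a simple cycle $\partial R$. These cycles form the \emph{boundary} of the piece. The next lemma restates the decomposition of Klein, Mozes, and Sommer~\cite{KMS}; see the appendix.

\begin{lemma}\label{lem:div}
For an increasing sequence $r_0,r_1,\ldots$ with $r_0$ sufficiently large, there are nested partitions of the faces of $G$ into pieces, one for each level $t$, with the following properties.
\begin{enumerate}
\item A level-$t$ piece has $O(r_t)$ vertices, $O(\sqrt{r_t})$ boundary vertices, and $O(1)$ holes. The level-$t$ boundaries have total size $O(n/\sqrt{r_t})$. If $r_t\geq n$, the only piece is $G$.
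\item For $t<t'$, the boundaries of the level-$t$ pieces inside one level-$t'$ piece form a graph with $O(r_{t'}/\sqrt{r_t})$ vertices and $O(r_{t'}/r_t)$ components.
\end{enumerate}
\end{lemma}

We number the faces in preorder of a dual spanning tree. A hole $R$ is then a union of $O(|\partial R|)$ intervals, so $O(|\partial R|)$ words suffice to test membership in $R$ by binary search.

A \emph{disk} is a plane graph bounded by a simple cycle whose inner faces are triangles. Every hole is a disk. For a piece $Q$, let $\hat Q$ be the triangulation obtained by placing in each hole of $Q$ a single \emph{hub}, adjacent to all vertices on the boundary of that hole. Deleting one hub gives a disk. In this disk, each remaining hub can be entered by one fixed edge and cannot be left, so distances in $Q$ are unchanged.

\paragraph{Tours.}
The \emph{tour} of a spanning tree $T$ of a plane graph walks once around $T$ and visits every corner of every face. Between two corners it either follows a tree edge or crosses a non-tree edge next to the current vertex. Either move is a \emph{dart}, whose \emph{tail} is the current vertex. Each edge gives two darts, which are \emph{reverses} of each other, and these pairs are nested like parentheses. The non-tree edges form a spanning tree of the dual, the \emph{cotree}. The two darts of a non-tree edge cut the tour into two arcs, which contain the corners on the two sides of its fundamental cycle.

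\paragraph{Sites and colorings.}
Let $D$ be a disk. A \emph{site} is a boundary vertex $s$ with a weight $\omega(s)$. Site $s$ \emph{beats} site $s'$ at $v$ if $\omega(s)+d_D(s,v)<\omega(s')+d_D(s',v)$, with ties broken by a fixed priority order on the sites. Unless stated otherwise, larger weight has priority, and then smaller vertex number. The \emph{owner} of $v$ in a set of sites is the site that beats all others at $v$. If $s$ beats $s'$ at a vertex of the shortest $s'$-to-$v$ path, then it does so at $v$. Hence the owner of $v$ owns its entire shortest path to $v$. In all sets that we consider, every site owns itself.

Surround $D$ by a \emph{ring}: a cycle with a copy $s^\circ$ of each boundary vertex $s$. Add the edges $ss^\circ$ and one diagonal in each resulting quadrilateral. Paths do not use these edges. Let $Z_1,\ldots,Z_r$ be nonempty sets of sites lying in disjoint arcs of the boundary. A vertex of $D$ gets color $i$ if its owner in $\bigcup_jZ_j$ belongs to $Z_i$. The ring is partitioned into $r$ arcs, where the $i$th has color $i$ and contains the copies of $Z_i$. By default, it starts at the copy of the first site of $Z_i$ in clockwise order. A face is \emph{trichromatic} if it is an inner face with three colors.

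\begin{lemma}\label{lem:tree}
For $r\geq2$, the duals of the edges with differently colored ends form a tree with $r$ leaves, all outside the ring. Its nodes of degree three are the trichromatic faces. In particular, for $r=3$ there is exactly one trichromatic face.
\end{lemma}
\begin{proof}
A triangle has zero, two, or three such edges, and the ring has $r$. Each color class is connected and meets the ring, so the duals form a forest. A forest with $r$ leaves and $c$ components cuts the extended disk into $r-c+1$ parts. These parts are the $r$ color classes, so $c=1$.
\end{proof}

\paragraph{Barriers and plans.}
We use the point location method of~\cite{GMWW} in the following form. A \emph{barrier} for a set $Z$ of sites is a simple curve with two ends on the ring, or a tripod with three, that crosses no edge. Its vertices in $D$ are those of at most three shortest paths. The paths start at distinct sites of $Z$, called \emph{guards}, and each guard owns all vertices of its path. The barrier cuts the extended disk into open \emph{sectors}.

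\begin{lemma}\label{lem:barrier}
If $s\in Z$ beats all guards at $v$, then $s$ and $v$ are in the same sector. The sector of a vertex of $D$ can be found with $O(\log n)$ distance and level ancestor queries in the shortest path trees of the guards.
\end{lemma}
\begin{proof}
If the shortest $s$-to-$v$ path met the barrier, a guard would beat $s$ at $v$. For the second claim, let $y$ be the best guard at $v$. For the same reason, its path to $v$ avoids the paths of the other guards. Binary search finds its last vertex on the barrier path of $y$. Either this is $v$, or the position of the next edge around this vertex gives the sector.
\end{proof}

A \emph{plan} for $Z$ is a decision tree whose internal nodes are barriers for $Z$, with one child per sector. Each leaf lists subsets of $Z$, called \emph{parts}. They must cover all sites that lie in every sector chosen on the way to that leaf. To find the owner of $v$, we follow the sectors containing $v$. By Lemma~\ref{lem:barrier}, the owner is a guard seen on the way or belongs to a part at the leaf.

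\begin{lemma}\label{lem:plan}
The union of $Z_1,\ldots,Z_r$ has a plan of size $O(r)$ and depth $O(\log r)$ in which each leaf lists at most two of the sets $Z_i$. Each barrier is determined by a trichromatic face and the owners of its vertices.
\end{lemma}
\begin{proof}
The tripod of a trichromatic face leads from its center to its three vertices. From each such vertex in $D$, it continues backwards along the shortest path to the owner $y$, and then to $y^\circ$. It meets the tree of Lemma~\ref{lem:tree} only at the center, so each sector contains one branch of that tree.

Suppress the nodes of degree two and take a centroid decomposition. A search ends at a tree edge $e$, separating colors $i$ and $j$, after choosing the sector containing $e$ at each non-leaf end of $e$. These sectors are bounded by legs of colors $i$ and $j$. Any other color class is connected and avoids these legs. So it meets the sector chosen at one end of $e$ only if both leaves bounding its ring arc lie at or beyond the other end. This is impossible if the other end is a leaf, and it cannot hold at both ends.
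\end{proof}

\section{The Oracle of Charalampopoulos et al.}\label{sec:old}
We briefly describe the oracle of~\cite{JACM}. Its details are not needed in our proofs. To find the distance from $u$ to $v$, it follows the shortest path out through the pieces containing $u$. It has three ingredients.

\paragraph{Shortest path trees:} Persistent trees represent shortest paths from boundary vertices, as in Klein's multiple-source algorithm~\cite{Klein}.

\paragraph{Voronoi diagrams:} Each boundary vertex $x$ of a piece stores Voronoi diagrams for the holes of the next larger piece. The sites are weighted by their distances from $x$.

\paragraph{Point location:} Locating $v$ in such a diagram gives the last vertex of the path on the next boundary. Long and Pettie~\cite{LP} showed how to narrow this down to two candidates, which are tried recursively.

\medskip
If piece sizes grow by a factor of $q^2$ per level, the diagrams take about $nq$ words per level. This is superlinear whether $q$ is large and the levels are few, or $q$ is small and the levels are many. One can shrink a diagram by grouping consecutive sites. But then a whole group must be tried recursively, and the group sizes multiply over the levels.

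\section{Linear Space Oracle}\label{sec:new}
We use logarithmically many levels, but spend $O(n)$ \emph{words} on only a constant number of them. Consecutive levels of this kind are related by a division into many pieces, as in~\cite{MW,MS,Nus}. On every other level we spend only $O(n)$ \emph{bits}. These bits say which triples of site sets meet in a trichromatic face. The faces themselves are recomputed during the query.

Fix a small constant $\delta>0$ and a large constant $q$, a power of two, to be chosen at the end. Let $k$ be minimal with $p=q^{2k}\geq n^\delta$. Apply Lemma~\ref{lem:div} with $r_t=p^2q^{2t}$. The levels $0,k,2k,\ldots,mk$ are \emph{major}, where $m\leq1/\delta$ and the only piece at level $mk$ is $G$. A computation is \emph{fast} if it takes $p^{O(1)}$ time, with an absolute constant in the exponent. Constant factors may depend on $\delta$ and $q$.

Every face stores the major pieces containing it. We store the hierarchy of pieces, all boundary cycles, and the membership intervals of all holes. For each hole $R$ of a major piece and all $y,y'\in\partial R$, we tabulate $d_R(y,y')$, the first and last edge of the shortest path, and the position of $y'$ in the tour of the shortest path tree of $y$. All this takes $O(n)$ space.

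Our goal is to support three operations on every hole $R$ of a major piece.
\begin{itemize}
\item $\Dist(y,v)$ returns $d_R(y,v)$, for $y\in\partial R$ and $v\in R$.
\item $\Anc(y,v,i)$ returns the $i$th vertex of the corresponding shortest path.
\item $\Tri(a,b,c)$ returns the face of $R$ whose vertices have three different owners among the sites $a,b,c$, or reports that there is none. The weights and priorities are part of the input.
\end{itemize}
Sections~\ref{sec:pieces} and~\ref{sec:sketch} provide fast access to shortest paths near a source. Sections~\ref{sec:planned} and~\ref{sec:chains} show how to search a group of sites without trying them all. Sections~\ref{sec:dist} and~\ref{sec:tri} then reduce each operation to few operations at the next major level.

\subsection{Shortest Path Trees in Pieces}\label{sec:pieces}
The following lemma is proved in the appendix.

\begin{lemma}\label{lem:persist}
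Consider a sequence of $O(N)$ trees on the same $N=O(n)$ nodes, with a common root and with $O(N)$ changes of parent edges in total. It can be stored in $O(N)$ words so that, in any of the trees, finding the length of a root path or the ancestor at a given depth is fast.
\end{lemma}

\begin{lemma}\label{lem:piece}
For a major piece $Q$, $O(|Q|)$ words suffice to make the following fast for the shortest path tree of any boundary vertex: \Dist, \Anc, finding the position of a corner in the tour, and \Find. Operation \Find\ identifies an unknown face of $\hat Q$ by asking, for $O(\log n)$ non-tree edges, on which side of the fundamental cycle it lies.
\end{lemma}
\begin{proof}
We treat each of the $O(1)$ holes separately. Let $o$ be its hub and $y_1,y_2,\ldots$ its boundary vertices. Let $T_i$ be the shortest path tree of $y_i$ together with the edge $oy_i$, rooted at $o$.

We count changes as in~\cite{Klein,CCE}. For a vertex $u\neq o$, the shortest paths from all $y_i$ to $u$ form a tree. With the edges at $o$, it cuts the sphere into \emph{wedges}. The root paths of $u$ in $T_i$ and $T_{i+1}$ differ by the boundary of the $i$th wedge. So the parent of $u$ changes only when this wedge contains a face at $u$.

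For an edge $uv$, consider the sum modulo two of $uv$ and the root paths of $u$ and $v$. Whether it separates two given faces changes at most four times, since a change requires a wedge of $u$ or $v$ to contain one of them. The sum separates the two faces at $uv$ exactly when $uv$ is a non-tree edge. It separates such a face from a fixed root face exactly when $uv$ is its parent edge in the cotree. Thus the trees and cotrees undergo $O(|Q|)$ changes. So do the tours, viewed as paths of corners ending at a fixed corner of the root face. We store all three sequences with Lemma~\ref{lem:persist}. For tours, this lets us convert between corners and positions.

In \Find, the corners not yet excluded form $O(\log n)$ intervals of the tour. The corners of a subtree of the cotree form one interval. Let $f$ be the deepest face whose subtree contains more than half of the remaining corners. It is an ancestor of the face of the median remaining corner, so binary search finds it. Asking about the at most three cotree edges at $f$ either identifies $f$ or halves the number of corners.
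\end{proof}

\subsection{Sketches of Shortest Path Trees}\label{sec:sketch}
A \emph{source} is a pair $(R,x)$, where $R$ is a hole of a piece $A$ and $x\in\partial R$. Its level is that of $A$. Let $t$ be the largest major level not above this, and let $P$ be the level-$(t+k)$ piece containing $A$. The \emph{regions} of $P$ are the level-$t$ pieces inside $P$ and the holes of $P$. Note that $R$ is a union of regions.

Let $T$ be the shortest path tree of $x$ in $R$, and let $W$ be the set of vertices of $R$ on region boundaries. A vertex is \emph{near} if it belongs to $P$. A \emph{hop} is a downward path in $T$ between two vertices of $W$ with no vertex of $W$ in its interior. Every hop is a shortest path in a region. The \emph{branch} of $w\in W$ consists of the vertices whose root path has $w$ as its last vertex in $W$. Branches are subtrees that partition the vertices of $R$.

Let $R'\subseteq R$ be a hole of $P$. A hop in $R'$ is a \emph{chord}. Let $R^+$ be the hole containing $R'$ of the piece one level above $A$, so that $R'\subseteq R^+\subseteq R$. The \emph{lane} of $s\in\partial R'$ is the last vertex of $\partial R^+$ on its root path. From the lane onwards, this path is a shortest path in $R^+$.

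\begin{lemma}\label{lem:sketch}
With $O(\sqrt{r_t})$ words per source, the following are fast.
\begin{enumerate}
\item For $w\in W$, find its distance from $x$, its last hop, and the hop containing its ancestor at a given depth. For $w\in\partial R'$, find its lane.
\item For an arc of $\partial R'$ and a vertex $s$ in it, find a chord from $s$ that ends outside the arc, if there is one.
\item Compare two darts in the tour of $T$, provided that each has a near tail or is the last dart of a hop.
\end{enumerate}
\end{lemma}
\begin{proof}
Contracting the branches turns $R$ into a planar graph $\Delta$ on $W$, and $|W|=O(p\sqrt{r_t})$. By~\cite{Fred}, we can \emph{mark} $O(\sqrt{r_t})$ vertices, including $x$, so that each component of the rest of $\Delta$ has at most $p^2$ vertices. We call these components \emph{clusters}.

The region boundaries in $R$ form a graph of bounded degree with $O(p)$ components, and $p\leq\sqrt{r_t}$. Deleting the marked vertices breaks it into $O(\sqrt{r_t})$ components, each contained in a cluster. We store one vertex of each, grouped by cluster. A graph search can then list the cluster of any vertex.

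Each marked vertex stores its distance, its last hop, and its last ancestor on each of the $O(1)$ cycles $\partial R^+$. Each cluster stores the marked vertices from which a hop leads into it. There are at most $p^2$ of these per cluster, and $O(\sqrt{r_t})$ in total by planarity. Run Bellman-Ford on a cluster and these vertices, with the distances inside the regions of $R$ as edges. This recovers all distances in the cluster. The last hop to $w$ starts at its tight predecessor farthest from $x$, and the lanes follow.

On a root path, fewer than $p^2+2$ hops separate consecutive marked vertices. A level ancestor structure~\cite{BF} on the marked vertices therefore completes the first claim.

For the second claim, the marked vertices cut $\partial R'$ into \emph{gaps}, each inside one cluster. Store all chords ending at marked vertices. For each marked $s$ and each gap, store one chord from $s$ into that gap, if there is one. By planarity, we store $O(\sqrt{r_t})$ chords. If a chord as required exists, then there is one that is stored, ends in the cluster of $s$, or ends in a gap containing an end of the given arc. We check all three possibilities.

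For the third claim, use binary search to find the last vertex $w\in W$ common to the root paths of the two tails. Extend each root path by its dart. If they leave $w$ by different edges, the cyclic order around $w$ decides. If they leave by the same dart and this is one of the given darts, it comes first. Otherwise both continue into the same region, and the tour of the shortest path tree of $w$ in that region decides. The required edges and positions come from Lemma~\ref{lem:piece} for a piece and from the table for a hole.
\end{proof}

The levels $t,\ldots,t+k-1$ have $O(n/\sqrt{r_t})$ sources in total. All sketches therefore fit in $O(n)$ words. We will add $O(\sqrt{r_t})$ more words to each source at a major level $t$.

\subsection{Searching Planned Sets}\label{sec:planned}
Fix a hole $D$ of a major piece. A \emph{call} is one of the three operations on $D$. A single site is a \emph{planned set} of height zero. A planned set of height at most $H$ has a plan of depth $O(\log q)$ with $O(\log q)$ parts per leaf, where every part is a planned set of height less than $H$. Producing the plan must be fast. Each barrier is either given explicitly or given by three parts. In the latter case, it is the tripod of their unique trichromatic face under the default ring coloring.

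Let $\Owner(Z,v)$ be the owner of $v$ in $Z$. For three sets in disjoint arcs and a given ring coloring, let $\Face(Z_1,Z_2,Z_3)$ be their trichromatic face. We compute it by testing for violated constraints, as in low-dimensional linear programming~\cite{Seidel}.

\begin{lemma}\label{lem:planned}
For planned sets of height at most $H$, \Owner\ and \Face\ take $(\log q)^{O(H)}\cdot O(\log n)$ calls and fast steps.
\end{lemma}
\begin{proof}
Consider first \Face\ for single sites $y_1,y_2,y_3$. If the face is in $D$, then \Tri\ finds it. If it has two ring vertices, it is at one of the three color changes of the ring. Otherwise it contains an edge of $\partial D$, say between $y_1$ and $y_2$. The ring has color 1 or 2 there, so this edge has an end of color 3. A shortest path from $y_3$ to any vertex of color 3 in this arc separates $y_1$ from $y_2$. Hence the arc is colored $1\cdots1\,3\cdots3\,2\cdots2$, and binary search finds both changes. We run these searches on all three arcs and check the candidates.

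For $\Owner(Z,v)$, we follow the plan. Each barrier costs at most one \Face\ and three \Owner\ computations of smaller height, followed by Lemma~\ref{lem:barrier}. We recurse on the parts at the leaf and compare the results with the guards.

Now let $z^*=\Face(Z_1,Z_2,Z_3)$. We reduce this problem to $O(\log q)$ problems in which $Z_1$ is replaced by a part or a single site. The ring coloring is kept fixed. If the vertex of $z^*$ with color 1 is in $D$, let $y^*$ be its owner. Then $z^*$ stays trichromatic when $Z_1$ is replaced by any subset containing $y^*$. If that vertex is on the ring, it stays trichromatic for every nonempty subset.

Follow the plan of $Z_1$. At a barrier with guard set $F$, compute $z=\Face(F,Z_2,Z_3)$. By the observation just made, applied to $F$, it suffices to try each guard alone and check the results with \Owner. If $z$ is trichromatic for $Z_1,Z_2,Z_3$, then $z=z^*$ by Lemma~\ref{lem:tree}, and we stop.

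Otherwise, a site of $Z_1$ takes over a vertex $u\in D$ of $z$ that had color 2 or 3. We find $u$ with \Owner\ and continue in its sector. To see that this is right, note that $z\neq z^*$, so $y^*$ exists and
\[
\Face(F\cup\{y^*\},Z_2,Z_3)=z^*\neq z.
\]
Hence $y^*$ also takes over a vertex $u'$ of $z$. At both $u$ and $u'$, all guards are beaten, so neither is on the barrier. They are equal or adjacent, so they lie in the same sector. By Lemma~\ref{lem:barrier}, this sector contains $y^*$. At a leaf, we try each part in place of $Z_1$ and check the results.

Applying this reduction to all three arguments gives $O(\log^3q)$ problems of smaller height, together with $O(\log^3q)$ barrier and \Owner\ computations. The cost therefore grows by a factor of $O(\log^4q)$ per unit of height.
\end{proof}

\subsection{Plans for Chains}\label{sec:chains}
We want to share plans between sources. Sites with a common lane $x'$ have the same weights from $x$ as from $x'$, up to an additive constant. The difficulty is that shortest paths may cross $\partial R'$ many times, so the lane may change very often along $\partial R'$. We use the crossings themselves as barriers, and pay only for the lane changes that remain.

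Fix a source $(R,x)$ and a hole $R'$ as in Section~\ref{sec:sketch}. Give each $s\in\partial R'$ the weight $d_R(x,s)$, up to a common additive constant. For $v\in R'$, a site attains $d_R(x,v)$ only if it lies on the root path of $v$. By the priority rule, each site therefore owns all vertices of its branch in $R'$.

Two chords can share an interior vertex only if they start at the same vertex and share a prefix. Pulling such prefixes apart, we can draw the chords as curves that meet only at their ends. They cut $R'$ into \emph{cells}.

Let $s_1,\ldots,s_\ell$ be vertices of $\partial R'$ in clockwise order. Their \emph{span} is the clockwise arc from $s_1$ to $s_\ell$. They form a \emph{chain} for the source if the following hold.
\begin{enumerate}
\item[(C1)] For $i<\ell$, either $s_{i+1}$ is the successor of $s_i$ on $\partial R'$, or they are the ends of a chord.
\item[(C2)] For $1<i<\ell$, if a chord has one end at $s_i$ and the other outside the arc from $s_{i-1}$ to $s_{i+1}$, then it starts at $s_i$ and ends outside the span.
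\end{enumerate}
A site with a chord as in (C2) is \emph{open}. Any interval of a chain is a chain. Consecutive vertices of a cell form a chain without open sites. Conversely, a chain with at least three sites and no open site consists of consecutive vertices of one cell.

\begin{lemma}\label{lem:inherit}
Let $Z$ be a chain with at least two sites, all with lane $x'$. Then $(R^+,x')$ is a source with the same piece $P$, and $Z$ is a chain for it, with the same weights up to a constant.
\end{lemma}
\begin{proof}
If the next level were major, then $R^+=R'$ and every site would be its own lane. So $P$ is unchanged. The path from $x'$ to a site of $Z$ in $R^+$ is a suffix of its path from $x$. This gives the claim about weights. It also shows that the chords in (C1) are chords for $x'$, and that every chord for $x'$ ending in $Z$ is a chord for $x$.

Consider a chord for $x'$ as in the hypothesis of (C2). It cannot end in $Z$, by (C2) for $x$. So it starts at $s_i$. It cannot end at another vertex of the span, since it would then cross a chord from (C1).
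\end{proof}

\begin{lemma}\label{lem:chains}
There is a table of $O(n\log n)$ bits with which every chain of $p^{O(1)}$ listed sites, for any source, is a planned set of height $O(\log_qn)$.
\end{lemma}
\begin{proof}
Let $Z$ be a chain whose span has $\lambda$ vertices. Whenever a set has only two sites, we split it into single sites. Otherwise we apply the following three kinds of plans in turn. Lemma~\ref{lem:sketch} provides the open sites and the lanes.

\emph{Cutting at open sites.} A chord from an open site $s$ to a vertex $s'$ outside the span, extended to $s^\circ$ and $s'^\circ$, is a barrier with guard $s$. Indeed, $s$ is the last site of $Z$ on the root path of each vertex of the chord. This barrier separates the sites before $s$ from those after $s$. Divide the span into $q$ arcs of at most $\lceil\lambda/q\rceil$ vertices, and take the first and last open site in each. Their barriers give a binary search plan. Each resulting part either lies in one of the arcs or has no open site. Parts of the second kind go to the next step.

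\emph{Cutting into blocks.} Number the vertices of $\partial R'$ in cyclic order. Cover the span of the part by $O(\log q)$ disjoint dyadic intervals contained in it, and $O(1)$ leftover arcs of at most $\lambda/q$ vertices. This plan has no barriers. The sites in a dyadic interval $I$ are exactly the vertices of a certain cell in $I$. We call such a set a \emph{block}. Blocks go to the next step.

\emph{Splitting a block.} Divide $I$ into $\min\{q,|I|\}$ equal subintervals. A \emph{change} is a pair of consecutive sites with different lanes, and is located at the first of them. The block is \emph{rich} if its changes occur in at least three subintervals. For a rich block, we take the plan of Lemma~\ref{lem:plan} for the nonempty subintervals. Its faces remain trichromatic when all other parts are removed, so each barrier is given by three parts. This plan takes $O(q\log q)$ bits and is read from the table. A block that is not rich is split, without barriers, into at most two subintervals and at most three intervals with a single lane each. The latter are treated as chains for their lanes, by Lemma~\ref{lem:inherit}.

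After these steps, every part either has a span of at most $\lceil\lambda/q\rceil$ vertices or has a source one level higher. The level can rise fewer than $k$ times. Hence the height is $O(\log_qn)$.

It remains to count rich blocks. Fix the source and $R'$. Take the plane graph formed by $\partial R'$ and the root paths of its vertices, with the chords pulled apart. Classify the vertices by their last ancestor on $\partial R^+$, with one more class for those that have none. Each class is connected. Contract the classes and delete loops. The result is a connected plane multigraph with $\nu\leq|\partial R^+|+1$ vertices.

If $\nu=1$, there are no changes. Otherwise all faces have length at least two, and Euler's formula gives $\sum_f(|f|-2)=2\nu-4$. The faces of length at least three thus have total length $O(\nu)$. The changes around one cell all appear on one face. So the cells with at least three changes have $O(\nu)$ changes in total.

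Only these cells have rich blocks. For a cell with $c$ changes, consider the binary trie of their positions. The interval of a rich block is at most $\log q$ levels above one of its fewer than $c$ branching nodes. So there are $O(\nu\log q)$ rich blocks for the source and $R'$. Over all sources of level $j$, their number is
\[
O\bigl(n/\sqrt{r_j}\bigr)\cdot O\bigl(\sqrt{r_{j+1}}\log q\bigr)=O(nq\log q).
\]
As $q$ is constant, there are $O(n\log n)$ rich blocks in all, and each has a plan of $O(1)$ bits.

A rich block is identified by its source, $R'$, $I$, and its first three sites. This key has $O(\log n)$ bits. We recognize rich blocks without the table, so the keys need not be stored. For $N$ such keys, there is a minimal perfect hash function with $O(N+\log n)$ bits and constant evaluation time~\cite{HT}. We use it to index an array of plans.
\end{proof}

\subsection{Distances in Holes}\label{sec:dist}
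From now on, $R$ is a hole of a piece at a major level $t$, and we use the notation of Section~\ref{sec:sketch}. A \emph{step} is a fast computation or an operation on a hole of $P$. Let
\[
Y=(\log q)^{c_0\log_qn}\log^{c_0}n,
\]
where $c_0$ is a sufficiently large absolute constant.

\begin{lemma}\label{lem:dist}
\Dist\ and \Anc\ on $R$ take $O(Y)$ steps. For a near vertex, finding its distance and its branch is fast.
\end{lemma}
\begin{proof}
Let $x$ be the source and $v$ the target. It suffices to find the root $y^*\in W$ of the branch of $v$. Both operations then reduce to Lemma~\ref{lem:sketch} and operations on single regions. So assume that $v\notin W$, and let $S$ be the region containing $v$. With weights $d_R(x,\cdot)$, the vertex $y^*$ is the owner of $v$ among the boundary vertices of $S$. It is enough to find a small set of candidates that contains it.

Cut each boundary cycle of each region into arcs of $p$ vertices, with one possibly shorter. If there are more than two arcs, source $x$ stores the plan of Lemma~\ref{lem:plan} for them, with explicit barriers. For a piece, we use the disk obtained by deleting the corresponding hub. These plans take $O(|W|/p)=O(\sqrt{r_t})$ words. Following them gives $O(\log n)$ guards and $O(1)$ arcs as candidates. If $S$ is a piece, we try all these vertices, and everything is fast by Lemma~\ref{lem:piece}.

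Suppose that $S$ is a hole $R'$, and consider a candidate arc $X$. Keep only the chords that end in $X$. There are at most $p$ of them, and they cut $R'$ into areas that form a tree under adjacency. For an area $\phi$, let $Z$ be its vertices in $X$, in the order of $X$. Then $Z$ is a chain. Condition (C1) is clear. A chord as in (C2) would cut $\phi$, so it was not kept and must end outside $X$.

We run a centroid search on the tree of areas. At $\phi$, we compute $s=\Owner(Z,v)$ by Lemmas~\ref{lem:planned} and~\ref{lem:chains} and add it to the candidates. Suppose that $y^*\in X\setminus Z$. Then $y^*$ lies strictly beyond exactly one chord $\gamma$ bounding $\phi$. The branch of $y^*$ avoids all chords bounding $\phi$, so the same holds for $v$, with the same $\gamma$.

If both ends of $\gamma$ are in $X$, then $s$ is one of them: the path to $v$ from any other site of $Z$ meets $\gamma$, whose vertices are owned by its ends. At most two chords bounding $\phi$ have an end outside $X$. So there are at most four possibilities for $\gamma$. We test the side of $v$ for each, as in Lemma~\ref{lem:barrier}, and continue beyond $\gamma$. If no such chord exists, we stop. If $y^*\in X$, it becomes a candidate within $O(\log n)$ rounds.
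\end{proof}

\subsection{Trichromatic Faces in Holes}\label{sec:tri}
We now implement $\Tri(a,b,c)$ on $R$. Like Mozes and Prigan~\cite{MP}, we search the shortest path tree of one site, guided by the colors adjacent to its class. We generate candidate faces and check each of them. We may therefore assume in the analysis that the trichromatic face $z^*$ exists.

Let $T$ be the shortest path tree of $a$, with its tour starting at the outer corner of $a$. Let $C$ be the set of vertices owned by $a$; it is a subtree containing the root. Let $\kappa$ be the corner of $z^*$ at its vertex in $C$. Finding the owner of a vertex takes three \Dist\ operations on $R$, and is fast for a near vertex. An \emph{exit} is a dart from $C$ to a vertex outside $C$.

\begin{lemma}\label{lem:compare}
If a non-tree edge has both ends in $C$, then $\kappa$ is not between its darts. If a dart has an end outside $C$, we can decide whether it precedes $\kappa$ by a binary search on the root path of its tail, testing the owners of $O(\log n)$ vertices.
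\end{lemma}
\begin{proof}
The vertices owned by $b$ form a connected set that meets the outer face. They cannot be enclosed by a cycle in $C$, which gives the first claim.

Contract the three color classes, and add edges from the outer corner of $a$ to $b$ and $c$ through the outer face. By planarity, the edges to $b$ are consecutive among the non-loop edges around $a$, and so are those to $c$. So the tour first meets all exits into one class and then all exits into the other. The cyclic order of $a,b,c$ tells which comes first. Corner $\kappa$ lies between the two groups. A dart with its tail outside $C$ is on the same side of $\kappa$ as the exit on the root path of its tail.
\end{proof}

\begin{lemma}\label{lem:tri}
\Tri\ on $R$ takes $O(Y\log^2n)$ steps.
\end{lemma}
\begin{proof}
We first confine $\kappa$ to two parts of the tour. We then search these parts, with one method for pieces and another for holes.

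\medskip\noindent\emph{Windows.}
Consider the sketch of $(R,a)$. Cut the tour at both darts of the tree edge entering each marked vertex. For each marked $w$, also list the hops from $w$ to unmarked vertices in tour order. Cut at the last dart of each hop that leads to a different cluster than the previous one. Clusters are connected and disjoint in $\Delta$, so no two of them alternate in the pattern $\Gamma,\Gamma',\Gamma,\Gamma'$ in this list. The number of cuts for $w$ is thus at most twice the number of clusters adjacent to $w$. By planarity, we obtain $O(\sqrt{r_t})$ intervals, called \emph{windows}. Each lies within the branches of one marked vertex and at most one cluster. We store the windows.

Add a hub outside $R$ and attach it to $T$ at $a$, so that the cotree has degree at most three. Take the minimal subtree of the cotree that spans the faces containing the first corners of the windows. Store all cotree edges at these faces and at the branching nodes of this subtree. Deleting the $O(\sqrt{r_t})$ stored edges splits the cotree into components. Each component is a single face, or is incident with at most two stored edges and contains no first corner. In the latter case, its corners form at most two arcs of the tour, and those at vertices of $R$ lie in at most two windows.

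A stored centroid decomposition locates the component of $z^*$ by testing its side for $O(\log n)$ fundamental cycles. For an edge of $R$, Lemma~\ref{lem:compare} does this. For an edge from the hub to $u$, we must compare $\kappa$ with the outer corner of $u$. If $u\notin C$, we use the exit on its root path. If $u\in C$, then $z^*$ is on the same side of this path as $b$. In total, $O(\log^2n)$ \Dist\ and \Anc\ operations give either $z^*$ or two windows, one of which contains $\kappa$.

For each of these windows, let $U$ consist of its marked vertex and its cluster. A dart is \emph{special} if its tail is in $U$ or if it is the last dart of a hop to $U$. By Lemma~\ref{lem:sketch}, sorting the special darts of the window is fast. They cut it into $O(p^2)$ \emph{segments}. Apart from outer corners, each segment lies in one branch and one region. We discard the segments whose branch root is not in $C$.

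\medskip\noindent\emph{Segments in pieces.}
Let $\sigma$ be a segment in a piece $Q$, in the branch of $y$. We show that a fast search finds $z^*$ if $\kappa\in\sigma$. We run it for every such segment and check the results, which is also fast.

Let $\tau$ be the tour of the shortest path tree of $y$ in $\hat Q$. The part $B$ of the branch that lies in $Q$ is a subtree of this tree. So $\sigma$ is obtained from a known arc $\tau_\sigma$ of $\tau$ by deleting the excursions out of $B$. To run \Find, we must decide on which side of a non-tree edge $e$ the corner $\kappa$ lies. It suffices to compare $\kappa$ with each dart $d$ of $e$ that lies in $\tau_\sigma$.

Let $d'=d$ if the tail of $d$ is in $B$. Otherwise, let $d'$ be the dart that starts the excursion containing $d$, found by binary search. Then $d'$ lies in $\sigma$, on the same side of $\kappa$ as $d$. If $d'$ has an end outside $C$, we apply Lemma~\ref{lem:compare}. Since $y\in C$, the search is confined to $Q$ and is fast.

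Suppose that both ends of $d'$ are in $C$. The tree darts of $T$ inside $\sigma$ are those of tree edges within $B$, so $d'$ is a non-tree dart of $T$. Hence $\kappa$ is not between $d'$ and its reverse, which we locate with Lemma~\ref{lem:sketch}. If the reverse is outside $\sigma$, this determines the side of $d'$ on which $\kappa$ lies. If it is inside, then both ends are in $B$, so $d'=d$, and the question about $e$ is answered directly.

\medskip\noindent\emph{Segments in holes.}
Let $R'\subseteq R$ be a hole of $P$. A remaining segment in $R'$ is \emph{live} if the following hold for every dart $d$ of an edge of $\partial R'$ in its window.
\begin{enumerate}
\item[(i)] If $d$ has an end outside $C$, the segment is on the same side of $d$ as $\kappa$.
\item[(ii)] If $d$ is a non-tree dart with both ends in $C$, the segment is not between $d$ and its reverse.
\end{enumerate}
The darts in (i) are sorted, so $O(\log n)$ applications of Lemma~\ref{lem:compare} settle them all. The rest of the test is fast. If $z^*$ is in $R'$, the segment containing $\kappa$ is live.

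Let $\sigma_1$ and $\sigma_2$ be live segments of one window, in this order. By (i), all darts of $\partial R'$ between them have both ends in $C$. By (ii), the non-tree ones have their reverses between $\sigma_1$ and $\sigma_2$ as well. Walk along the tour from $\sigma_1$, and on meeting a non-tree dart of $\partial R'$, skip to just after its reverse. As the pairs are nested, this walk reaches $\sigma_2$.

The walk stays in $R'$ and crosses no chord; it follows the boundary of one cell. The roots of the branches that it visits are consecutive vertices of this cell, so they form a chain. They all lie in $C$. Otherwise, the first one outside $C$ would be entered from its parent, and its subtree would be toured between $\sigma_1$ and $\sigma_2$. This includes its darts on $\partial R'$, contradicting (i).

For each window, we compute the chain from its first to its last live segment. Doing the same for $b$ and $c$ gives at most two chains for each color and each hole $R'$. If $z^*$ is in $R'$, then for each color one chain comes from a walk through the corner of $z^*$ with that color. Call these chains $J_a,J_b,J_c$. Each contains the branch root of the corresponding vertex of $z^*$.

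Their spans are disjoint. Indeed, the sites of $J_b$ are connected to $z^*$ within $R'$ through vertices owned by $b$, using the edges and chords from (C1) and the branch containing its vertex of $z^*$. Every vertex in the span of $J_a$ is a site of $J_a$, or is separated from $z^*$ in $R'$ by a chord owned by $a$. So this span contains no site of $J_b$. The same holds for all other pairs.

Weight $s\in J_a$ by $\omega(a)+d_R(a,s)$, and similarly for $J_b$ and $J_c$. Break ties between different chains by the priorities of $a,b,c$, and within a chain by the usual rule. Every site then owns itself. The three vertices of $z^*$ keep their colors, so $z^*=\Face(J_a,J_b,J_c)$. We compute \Face\ by Lemmas~\ref{lem:planned} and~\ref{lem:chains} for each of the $O(1)$ triples of chains with disjoint spans, and check the results.
\end{proof}

\subsection{Answering a Query}
All the ingredients are now in place.

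\begin{theorem}\label{thm:main}
For every fixed $\epsilon>0$, an $n$-vertex planar directed graph with real edge lengths and no negative cycles can be preprocessed in expected polynomial time into a data structure of $O(n)$ words that reports the exact distance between any two vertices in $O(n^\epsilon)$ worst-case time.
\end{theorem}
\begin{proof}
Each of the at most $1/\delta+1$ major levels contributes $O(n)$ words for the hole tables, Lemma~\ref{lem:piece}, the sketches, and their additions in Sections~\ref{sec:dist} and~\ref{sec:tri}. The table of Lemma~\ref{lem:chains} has $O(n\log n)$ bits, which is $O(n)$ words. Everything can be built in expected polynomial time from explicit shortest path trees.

Given $u$ and $v$, let $A$ be a level-$0$ piece containing $u$. Run Dijkstra's algorithm from $u$ on $A$ together with the distance tables of its holes. This is fast and gives the distances in $G$ to all vertices of $A$. If $v\notin A$, let $R$ be the hole of $A$ containing $v$. Considering the last vertex of the shortest path on $\partial R$, we get
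\[
d_G(u,v)=\min_{y\in\partial R}\bigl\{d_G(u,y)+d_R(y,v)\bigr\}.
\]
This takes $O(p)$ \Dist\ operations on $R$.

By Lemmas~\ref{lem:dist} and~\ref{lem:tri}, an operation at one major level causes $O(Y\log^2n)$ fast computations and operations at the next. The recursion ends because $G$ has no holes. Since
\[
Y=n^{c_0\log\log q/\log q}\log^{c_0}n,
\]
we can choose the constant $q$ so that $Y\log^2n=O(n^{\delta^2})$. Fast computations make no operations on holes, so their cost is not multiplied over the levels. The query time is therefore
\[
O(n^{\delta^2})^{m}\cdot p^{O(1)}=n^{O(\delta)},
\]
with an absolute constant in the exponent. Taking $\delta$ to be a small enough multiple of $\epsilon$ completes the proof.
\end{proof}

\section{Concluding Remarks}\label{sec:end}
We have lowered the query time of linear space exact distance oracles for planar directed graphs from $O(n^{1/2+\epsilon})$ to $O(n^\epsilon)$. Letting $\epsilon$ tend to zero sufficiently slowly gives $n^{o(1)}$ query time in $O(nf(n))$ space, for any function $f$ that tends to infinity.

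Our preprocessing is much slower than the $O(n\log n)$ time of~\cite{MS}, and the constant in our space bound grows exponentially with $1/\epsilon^2$, up to a logarithmic factor in the exponent. We leave the improvement of both as open problems. We also do not know whether strictly linear space allows subpolynomial query time.

\newpage
\section*{Appendix}
\subsection*{Proof of Lemma~\ref{lem:div}}
Klein, Mozes, and Sommer~\cite{KMS} recursively partition the faces of a triangulation by cycle separators. For every $r$ above a constant, the resulting tree contains a partition into $O(n/r)$ face sets. Each has $O(r)$ vertices, of which $O(\sqrt r)$ are shared with other sets, and its complement has $O(1)$ components in the dual. The partitions for different values of $r$ are nested. Their analysis, started at a set of the partition for $r'>r$, shows that this set contains $O(r'/r)$ sets of the partition for $r$.

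We take as pieces the dual components of these sets. Consider one set whose complement has $\eta$ components. Form the connected bipartite adjacency graph between its pieces and these components, and take a spanning tree. The number $h(Q)$ of holes of a piece $Q$ is at most its degree in this tree. So $\sum_Q(h(Q)-1)\leq\eta-1=O(1)$. Since $G$ has bounded degree, the boundaries of these pieces have total size $O(\sqrt r)$. This proves everything except the bound on the number of components.

The incidences between the faces and the components of a plane graph form a tree. For the graph in the lemma, the faces are the level-$t$ pieces $Q$ and the holes of the level-$t'$ piece. It therefore has at most $1+\sum_Q(h(Q)-1)=O(r_{t'}/r_t)$ components.\qed

\subsection*{Proof of Lemma~\ref{lem:persist}}
We contract the edges that are common to an interval of trees, as in~\cite{DKPW}. Build a hierarchy of intervals of the sequence, with degree at most $p$, height $O(1/\delta)$, and single trees as leaves. For an interval $I$, let $V_I$ consist of the root and the nodes whose parent edge is not constant on $I$. Add one extra interval on top, covering the whole sequence, for which $V_I$ contains all nodes. On each level, the sets $V_I$ have total size $O(N)$.

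For $v\in V_I$ and a tree in $I$, the \emph{$I$-jump} from $v$ is the path to its first proper ancestor in $V_I$. It depends only on the parent edge of $v$. We store its end, length, and number of edges for each parent edge that $v$ has during $I$. This takes $O(N)$ words per level.

Let $J$ be a child of $I$. The $I$-jumps from $V_I\setminus V_J$ are constant on $J$ and form a forest with roots in $V_J$. Select the non-root nodes whose depth in this forest lies in the least frequent residue class modulo $p$. For each, store its root in the forest and the length and number of edges of the path to it. Also store a level ancestor structure~\cite{BF} on the selected nodes. At most $|V_I|/p$ nodes are selected, so all children of $I$ together need $O(|V_I|)$ words. From any node of $V_I$, at most $p$ jumps lead to a selected node or to $V_J$.

For a given tree, let $I_0,I_1,\ldots$ be the intervals containing it, from the top down. The root path of a node splits into stretches, where the $j$th consists of $I_j$-jumps and ends at the first node in $V_{I_{j+1}}$. Each stretch can be traversed with $O(p)$ lookups in sorted arrays. This gives the length of the root path.

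To find an ancestor at a given depth, identify its stretch. A binary search over selected nodes and $O(p)$ jumps locate the $I_j$-jump containing it. If it is not an end of this jump, restart from the second node of the jump. The ancestor now precedes every node of $V_{I_j}$ on the root path, so it lies in a stretch of smaller index. Since $I_0$-jumps are single edges, there are $O(1/\delta)$ restarts.\qed

\begin{thebibliography}{99}
\bibitem{BF} M. A. Bender and M. Farach-Colton. The level ancestor problem simplified. \emph{Theoret. Comput. Sci.} 321, 2004.
\bibitem{Cab} S. Cabello. Subquadratic algorithms for the diameter and the sum of pairwise distances in planar graphs. \emph{ACM Trans. Algorithms} 15, 2019.
\bibitem{CCE} S. Cabello, E. W. Chambers, and J. Erickson. Multiple-source shortest paths in embedded graphs. \emph{SIAM J. Comput.} 42, 2013.
\bibitem{JACM} P. Charalampopoulos, P. Gawrychowski, Y. Long, S. Mozes, S. Pettie, O. Weimann, and C. Wulff-Nilsen. Almost optimal exact distance oracles for planar graphs. \emph{J. ACM} 70(2), 2023.
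\bibitem{CDW} V. Cohen-Addad, S. Dahlgaard, and C. Wulff-Nilsen. Fast and compact exact distance oracle for planar graphs. FOCS 2017.
\bibitem{DKPW} D. Das, E. Kipouridis, M. Probst Gutenberg, and C. Wulff-Nilsen. A simple algorithm for multiple-source shortest paths in planar digraphs. SOSA 2022.
\bibitem{FR} J. Fakcharoenphol and S. Rao. Planar graphs, negative weight edges, shortest paths, and near linear time. \emph{J. Comput. System Sci.} 72, 2006.
\bibitem{Fred} G. N. Frederickson. Fast algorithms for shortest paths in planar graphs, with applications. \emph{SIAM J. Comput.} 16, 1987.
\bibitem{GMWW} P. Gawrychowski, S. Mozes, O. Weimann, and C. Wulff-Nilsen. Better tradeoffs for exact distance oracles in planar graphs. SODA 2018.
\bibitem{HT} T. Hagerup and T. Tholey. Efficient minimal perfect hashing in nearly minimal space. STACS 2001.
\bibitem{Klein} P. N. Klein. Multiple-source shortest paths in planar graphs. SODA 2005.
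\bibitem{KMS} P. N. Klein, S. Mozes, and C. Sommer. Structured recursive separator decompositions for planar graphs in linear time. STOC 2013. arXiv:1208.2223.
\bibitem{LP} Y. Long and S. Pettie. Planar distance oracles with better time-space tradeoffs. SODA 2021.
\bibitem{MP} S. Mozes and D. Prigan. Distances in planar graphs are almost for free! arXiv:2603.26313, 2026.
\bibitem{MS} S. Mozes and C. Sommer. Exact distance oracles for planar graphs. SODA 2012. arXiv:1011.5549.
\bibitem{MW} S. Mozes and C. Wulff-Nilsen. Shortest paths in planar graphs with real lengths in $O(n\log^2n/\log\log n)$ time. ESA 2010.
\bibitem{MVV} K. Mulmuley, U. V. Vazirani, and V. V. Vazirani. Matching is as easy as matrix inversion. \emph{Combinatorica} 7, 1987.
\bibitem{Nus} Y. Nussbaum. Improved distance queries in planar graphs. WADS 2011.
\bibitem{Seidel} R. Seidel. Small-dimensional linear programming and convex hulls made easy. \emph{Discrete Comput. Geom.} 6, 1991.
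\end{thebibliography}
\end{document}
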